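# Multipliers in several complex variables: independence in all periods and generic injectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gorbovickis and Taflin proved that eigenvalues of periodic cycles, as many as the dimension of the moduli space, are algebraically independent if they belong to distinct cycles of periods at least 4. For regular polynomial endomorphisms of $\mathbb C^n$ we remove both hypotheses. For endomorphisms of $\mathbb P^n$, $n\ge2$, we remove the hypothesis on the periods. We then prove that in both settings a general map is determined up to conjugacy by the Jacobian determinants of its cycles. This extends the generic injectivity theorem of Ji and Xie to every dimension.

## 1. Introduction

Throughout, $n,d\ge2$ and $N=\binom{n+d}{n}-n-1$. Let $\mathcal E$ be the space of degree $d$ endomorphisms of $\mathbb P^n$. Let $\mathcal P\subset\mathcal E$ be the space of degree $d$ polynomial maps of $\mathbb C^n$ that extend to $\mathbb P^n$. We write
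$$(\mathcal H,\mathbb X,\mathbf G,D)=(\mathcal P,\ \mathbb A^n,\ \mathrm{Aff}_n,\ nN)\quad\text{or}\quad(\mathcal E,\ \mathbb P^n,\ \mathrm{PGL}_{n+1},\ (n+1)N).$$
The group $\mathbf G$ acts on $\mathcal H$ by conjugation with finite stabilizers [PST], and $D=\dim\mathcal H-\dim\mathbf G$.

Cycles lie in $\mathbb X$, and periods are exact. A general map has $\nu_p\sim d^{np}/p$ cycles of period $p$. An *eigenvalue function* is an eigenvalue of $Df^p$ at a $p$-cycle $c$ of the generic map, viewed in a fixed algebraic closure of $\mathbb C(\mathcal H)$. Let $\mathrm{Sp}(c)$ be the set of the $n$ eigenvalue functions of $c$. Their product $J_c$ is the *Jacobian* of $c$.

Let $\mu_p(f)$ be the multiset of characteristic polynomials of the $p$-cycles, and let $\chi_p(f)$ be the multiset of their Jacobians. Eigenvalue functions are integral over the normal ring $\mathbb C[\mathcal H]$, so $\mu_p$ and $\chi_p$ are morphisms on all of $\mathcal H$. Let $r_p$ be the transcendence degree of the set of all eigenvalue functions of period $p$. Thus $r_p=D$ means that $\mu_p$ is generically finite modulo conjugacy.

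### Previous results

For $n\ge2$, the best result I know is due to Gorbovickis and Taflin [GT, Theorems 1.1 and 1.2]: any $D$ eigenvalue functions of **distinct** cycles of periods **at least 4** are algebraically independent. On $\mathcal E$ with $n=d=2$ they require periods at least 5. Hence the multipliers determine a general map up to **finitely many** conjugacy classes. This was first shown in [GTV] for $\mathcal E$, and for $\mathcal P$ when $n=2$. Fixed points of quadratic maps of the plane are studied in [GR].

More is known in dimension one. Gorbovickis proved the sharp independence theorems [G1, G2]. Ji and Xie [JX] proved that the multiplier spectrum is generically injective. Periods one and two suffice, by Huguin [H] for polynomials and G.-R. Zhang [ZG] for rational maps.

### New results

**Theorem A.** *On $\mathcal P$, any $nN$ distinct eigenvalue functions are algebraically independent over $\mathbb C$.*

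The periods are arbitrary, and any number of the functions may belong to the same cycle. Since any $nN+1$ eigenvalue functions are dependent, this is optimal.

**Theorem B.** *On $\mathcal E$, with no condition on the periods:*

1. *any $(n+1)N$ eigenvalue functions of distinct cycles are algebraically independent;*
2. *any $nN$ distinct eigenvalue functions are algebraically independent.*

Part 1 fails for $n=1$, $d\ge3$, because of the holomorphic index formula.

Call a conjugacy-invariant morphism $\tau$ on $\mathcal H$ *generically injective* if there is a dense Zariski open set $U$ such that $\tau^{-1}(\tau(f))=\mathbf G\cdot f$ for all $f\in U$.

**Theorem C.** *Let $\mathcal H=\mathcal P$ or $\mathcal E$.*

1. *For some $P=P(n,d)$, the map $(\chi_1,\dots,\chi_P)$ is generically injective.*
2. *If $r_q=D$, then $(\mu_q,\chi_p)$ is generically injective for every sufficiently large prime $p$.*

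We show that $r_q=D$ for all $q\ge1$ on $\mathcal P$. On $\mathcal E$ it holds for all $q\ge3$, and for $q=1,2$ outside the short list in Proposition 4. So eigenvalue functions give transcendence bases, and their symmetric functions generate the function field of the moduli space.

I do not obtain an explicit $P$, and I do not decide whether Theorem B(1) holds with repeated cycles.

## 2. Monodromy and minimal relations

The only result we use from [GT] is the following. Here $\mathrm{Gal}$ is the absolute Galois group of $\mathbb C(\mathcal H)$.

**Monodromy theorem** ([GT, Theorems 1.6 and 1.7]). *Fix periods $p_1,\dots,p_s$. Then $\mathrm{Gal}$ is transitive on tuples $(z_1,\dots,z_s)$ of points with these periods lying in distinct cycles. It remains transitive when an eigenvalue is also marked at each $z_i$.*

The *type* of a finite set $C$ of eigenvalue functions is the multiset of pairs (period of $c$, $|C\cap\mathrm{Sp}(c)|$), over the cycles $c$ that contribute to $C$.

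**Lemma 1.** *Sets of the same type are Galois conjugate.*

*Proof.* Consider all cycles up to some period, and let $H\trianglelefteq\mathrm{Gal}$ be the subgroup fixing them pointwise. By the monodromy theorem it suffices to show that $H$ is transitive on families of subsets $C_c\subset\mathrm{Sp}(c)$ of given sizes. For $n=2$ this is again the monodromy theorem. Let $n\ge3$.

Let $H_{c'}\trianglelefteq H$ be the subgroup fixing $\mathrm{Sp}(c')$ pointwise. We claim that for $c\ne c'$ it induces the full symmetric group on $\mathrm{Sp}(c)$. By the monodromy theorem, we may choose $c,c'$ freely among distinct cycles with the given periods $p,q$.

Take a product map $(h_1(z_1),\dots,h_n(z_n))$ with $h_1=\dots=h_m=h$, the polynomials being otherwise general. Its periodic points are simple, including those at infinity, so small loops near it act through $H$. Let $c$ pass through $(x_1,\dots,x_n)$, where each $x_k$ has period $p$ under $h_k$ and $x_1=\dots=x_m$.

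Perturb the first $m$ components by polynomials in $z_1,\dots,z_m$. The leading $m\times m$ block $M$ of $Df^p$ is initially a scalar matrix $\lambda I$. Varying the $h_k$ produces all diagonal variations of $M$. If $B$ has zero row sums, adding $h'(z_k)\sum_{j\le m}B_{kj}z_j$ to the $k$-th component preserves $c$ and gives $M=\lambda(I+B)^p$. So $M$ is a submersion, and small loops permute its $m$ eigenvalues arbitrarily.

Taking $m=n$ shows that $H$ induces $\mathfrak S_n$ on $\mathrm{Sp}(c)$. Now take $m=2$. Let $c'$ pass through $(y_1,\dots,y_n)$, where $y_1\ne y_2$ are fixed by $h$ and the other $y_k$ have period $q$. Its eigenvalues are distinct, so $H_{c'}$ induces a transposition on $\mathrm{Sp}(c)$. The claim follows by normality.

An iterated commutator of the groups $H_{c'}$, $c'\ne c$, lies in their intersection. Its image in $\mathfrak S_n$ contains $\mathfrak A_n$, because $[\mathfrak A_n,\mathfrak S_n]=\mathfrak A_n$. Finally, $\mathfrak A_n$ is transitive on subsets of each size. ∎

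A *circuit* is a minimal algebraically dependent set $C$ of eigenvalue functions. It has transcendence degree $|C|-1$.

**Lemma 2.** *Let $C$ be a circuit.*

1. *If $c$ contributes to $C$, then all of $\mathrm{Sp}(c)$ is algebraic over $\mathbb C(C)$.*
2. *If some $p$-cycle contributes exactly one element to $C$, then $|C|>r_p$.*

*Proof.* Suppose that replacing $\lambda\in C$ by $\lambda'\notin C$ preserves the type. By Lemma 1 the new set is a circuit, so $\lambda'$ is algebraic over $\mathbb C(C)$. This gives (1). In case (2) it also applies to every eigenvalue of every $p$-cycle that does not contribute to $C$. ∎

## 3. Proof of Theorem A

**Proposition 3.** *For any $p_1,\dots,p_N\ge1$ there are $N$ distinct cycles with these periods whose $nN$ eigenvalues are algebraically independent on $\mathcal P$, and hence on $\mathcal E$.*

This implies Theorems A and B(2). Indeed, by Lemma 1 the full spectra of any $N$ cycles are independent. If a circuit $C$ involves $s$ cycles, Lemma 2(1) gives $|C|-1\ge n\min(s,N)$. Since $|C|\le ns$, this forces $|C|>nN$. The proposition also gives $r_p\ge nN$ for all $p$.

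We use repeatedly that independence of differentials persists under small holomorphic perturbations.

### 3.1. Two operators

Let $P$ be monic of degree $d$ with simple roots. Identify functions on its roots with polynomials of degree $<d$. Put
$$\Theta\phi=\sum_{P(x)=0}\frac{\phi(x)}{P'(x)},\qquad La=(a/P')'\big|_{P=0}.$$
By Lagrange interpolation, $\Theta z^i=0$ for $i\le d-2$ and $\Theta z^{d-1}=1$.

Given $a$ of degree $<d$, let $u$ interpolate $-a/P'$ and write $a=qP-uP'$. Then $La=q-u'=:Tu$, where
$$T1=0,\qquad Tz^i=(d-i)z^{i-1}+\text{lower terms}\quad(1\le i<d).\tag{1}$$
Consequently $\Theta L=0$, and $La=0$ only if $a\in\mathbb CP'$. In particular, $L$ is injective on polynomials of degree $\le d-2$.

Now let $X^0=(P_1(z_1),\dots,P_n(z_n))$, where $P_k$ has roots $s_{k,0},\dots,s_{k,d-1}$. Let $Z$ be its grid of zeros. For $x\in Z$ put $m_k=P_k'(x_k)$. Write $\Theta_k,L_k$ for the operators in the $k$-th variable. Put
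$$\Sigma=\{I\in\{0,\dots,d-1\}^n:|I|\le d\},\qquad U_k=\mathrm{span}\{z^I:I\in\Sigma,\ i_k\le d-2\}.$$
Then $|\Sigma|=N+1$ and $\dim U_k=N+1-n$. We identify $I$ with the point $(s_{k,i_k})_k$ of $Z$. The set $\Sigma$ contains the $n$ full grid lines in direction $k$ that pass through $0$ and through the $e_j$, $j\neq k$.

For general roots,
$$U_k\ni a\longmapsto (L_ka)|_\Sigma\quad\text{is injective.}\tag{2}$$
To see this, note that the matrix $(L_kz^j(s_{k,i}))_{i<d,\,j<d-1}$ has full column rank. Its leading minors are therefore nonzero for some ordering of the roots, hence for general ordered roots. So there are polynomials of degrees $j=0,\dots,d-2$ whose images under $L_k$ vanish at $s_{k,i}$ for $i<j$ but not for $i=j$. Use these in the variable $z_k$, and Newton bases in the other variables. Their products make the map (2) triangular, with nonzero diagonal, on $\{I\in\Sigma:i_k\le d-2\}$. For $d=2$ this works for any distinct roots.

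### 3.2. A degeneration

Let $X$ be near $X^0$. For each continued zero $x\in Z$ put $A_x=DX(x)$, and let $\Delta_k(x)$ be the leading $k\times k$ minor of $A_x$, with $\Delta_0=1$.

Given a primitive cyclic word $x^1\cdots x^p$ in the zeros, the implicit function theorem solves $X(z^i)=tz^{i+1}$ with $z^i\to x^i$ as $t\to0$. This is a $p$-cycle of $f=X/t$, and $t^pDf^p\to A_{x^p}\cdots A_{x^1}$. Distinct cyclic words give distinct cycles.

Next replace $X$ by $\mathrm{diag}(1,s,\dots,s^{n-1})X$ and let $s\to0$. After division by $s^{pk(k-1)/2}$, the trace of the $k$-th exterior power of this product tends to $\prod_i\Delta_k(x^i)$.

Choose $o\in\Sigma$ and set $p(o)=0$. Distribute $p_1,\dots,p_N$ over the other points as labels $p(x)$. To $x\ne o$ attach the word $o^{p(x)-1}x$. Put $\ell_k=\log(\Delta_k/\Delta_{k-1})$. It now suffices to show that the $nN$ functions
$$\ell_k(x)+(p(x)-1)\ell_k(o),\qquad x\in\Sigma\setminus\{o\},\quad 1\le k\le n,\tag{3}$$
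have independent differentials at some $X$.

Take $X=X^0+\epsilon Y$, with $Y$ chosen below. We use three kinds of variations:

- Add $W$, with $W_k\in U_k$. At $\epsilon=0$ the zeros move by $\dot x_k=-W_k/m_k$, so $\dot\ell_k=L_kW_k$.
- For $j<k$, add a multiple of $X_k$ to $X_j$, at speed $\beta_{jk}/\epsilon$. This adds a multiple of row $k$ to row $j$ in every $A_x$.
- For $j<k$, precompose $X$ with the elementary linear map that adds a multiple of column $k$ to column $j$, at speed $\gamma_{jk}/\epsilon$.

There are $n(N+1-n)+n(n-1)=nN$ parameters. The last two operations change only the $\Delta_i$ with $j\le i<k$. The off-diagonal entries of $A_x$ are those of $\epsilon DY(x)+O(\epsilon^2)$. So the derivative of each such $\log\Delta_i$ tends to $w_{jk}/m_j$ as $\epsilon\to0$, where
$$w_{jk}=\beta_{jk}\,\partial_jY_k+\gamma_{jk}\,\partial_kY_j .$$
The limiting variation of $\ell_k$ is therefore
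$$\phi_k=L_kW_k+\sum_{l>k}\frac{w_{kl}}{m_k}-\sum_{j<k}\frac{w_{jk}}{m_j}.$$

Suppose that the limiting variations of (3) vanish. Then $\phi_k=t_k\,(p-1)$ on $\Sigma$ for constants $t_k$. Apply $\Theta_k$ and put $\pi_k=\Theta_kp$. On each of the $n$ full lines in direction $k$,
$$\sum_{l>k}\Theta_k\Big(\frac{w_{kl}}{m_k}\Big)-\sum_{j<k}\frac{\Theta_kw_{jk}}{m_j}=t_k\pi_k.\tag{4}$$

We show, by descending induction on $k$, that $t_k=0$, that $\gamma_{jk}=0$ for $j<k$, and that $\beta_{kl}=0$ for $l>k$. At step $k$ we may use $\gamma_{kl}=0$ for $l>k$. Once this is done, (2) gives $W=0$, and Proposition 3 follows.

### 3.3. The case $d\ge3$

Take $s_{k,0}=0$, the other roots general, $o=0$, and
$$Y_k=z_k\sum_{j<k}z_j+\frac1d\sum_{l>k}z_l^d.$$
Then $w_{jk}=\beta_{jk}z_k+\gamma_{jk}z_k^{d-1}$, and (4) reads
$$\sigma_k\sum_{l>k}\beta_{kl}x_l-\sum_{j<k}\frac{\gamma_{jk}}{m_j}=t_k\pi_k,\qquad\sigma_k=\sum_{x_k}m_k^{-2}.$$
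Here $\sigma_k\neq0$ in general, since it is positive for real roots.

Put $\rho_j=P_j'(0)/P_j'(s_{j,1})$. The first sum vanishes on the lines through $0$ and $e_j$, $j<k$. Eliminating the $\gamma_{jk}$ from these equations gives
$$t_k\Big(\pi_k(0)-\sum_{j<k}\frac{\pi_k(e_j)-\pi_k(0)}{\rho_j-1}\Big)=0.$$
The bracket is nonzero for general roots. Indeed, $\pi_k$ depends only on $P_k$, and $\pi_k(0)\not\equiv0$ because $p$ is not constant on the line through $o$. Also $\rho_j\to\infty$ as $s_{j,2}\to s_{j,1}$.

So $t_k=0$, and then $\gamma_{jk}=0$. The lines through $e_l$, $l>k$, give $\beta_{kl}=0$.

### 3.4. The case $d=2$

Take $P_k=z_k(z_k-1)$, so that $m_k=1/m_k=2x_k-1$. Choose $o=e_{n-1}$, and distribute the labels so that
$$p(e_i)\le p(0)\le p(e_j+e_k)\qquad\text{for all }i\text{ and all }j\ne k.$$
Put $Y_k=\frac12\sum_{l>k}z_l^2+Q_k$, where
$$Q_1=0,\qquad Q_l=z_{l-1}\Big(z_n+\sum_{j\le l-2}z_j\Big)\quad(1<l<n),\qquad Q_n=\sum_{j<n}z_j.$$
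The coefficient of $z_k$ in $w_{jk}$ is $\gamma_{jk}$. Extend $\pi_k$ to an affine function of $(x_j)_{j\ne k}$. Then (4) becomes an identity of affine functions:
$$2\sum_{l>k}\beta_{kl}\,\partial_kQ_l-\sum_{j<k}\gamma_{jk}(2x_j-1)=t_k\pi_k.\tag{5}$$

For $k\le n-2$, the functions $\partial_kQ_l$ with $l>k$ are
$$x_n+\sum_{j<k}x_j,\qquad x_{k+1},\ \dots,\ x_{n-2},\qquad 1.$$
For $k=n-1$ there is only the function $1$. So for every $k$ the functions on the left of (5) are linearly independent, and it suffices to prove $t_k=0$.

The coefficient of $x_j$ in $\pi_k$ is $p(0)+p(e_j+e_k)-p(e_j)-p(e_k)$. It is positive if $n-1\in\{j,k\}$. The left side of (5) does not involve $x_{n-1}$ if $k\le n-2$, and does not involve $x_n$ if $k=n-1$. So $t_k=0$ in these cases.

For $k=n$ the left side vanishes at $(\frac12,\dots,\frac12)$, whereas
$$2\pi_n(\tfrac12,\dots,\tfrac12)=(n-3)\big(p(0)-p(e_n)\big)+\sum_{j<n}\big(p(e_j+e_n)-p(e_j)\big).$$
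This is positive for $n\ge3$. For $n=2$ it equals $p(e_2)+p(e_1+e_2)-p(0)>0$. So $t_n=0$. This proves Proposition 3. ∎

## 4. Proof of Theorem B(1)

**Proposition 4.** *On $\mathcal E$ we have $r_p=(n+1)N$, except possibly when*
$$(n,d,p)=(2,2,2),\quad(3,4,1),\quad\text{or}\quad(2,d,1)\text{ with }d\ge3.$$
*In these cases $r_p\ge\nu_p$.*

Theorem B(1) follows. Suppose that $C$ is a circuit of size at most $D$ whose elements belong to distinct cycles. By Lemma 2(2), every period $p$ occurring in $C$ satisfies $r_p<|C|$, so it is in the list. For given $(n,d)$ there is at most one such $p$. Then $|C|\le\nu_p\le r_p$, a contradiction.

### 4.1. Periods $p\ge2$

As in [GT], we differentiate near the power map. Let $f_k=z_k^d+c_k$, with the $c_k$ small and general. Consider the variations $(f_k+\epsilon Y_k)/(1+\epsilon Y_0)$, where
$$Y_0,\dots,Y_n\in\mathrm{span}\{z^I:I\in\Sigma\setminus\{0\}\}.$$
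They form a space of dimension $(n+1)N$. At an affine cycle, $Df^p$ is diagonal with distinct entries. So to first order the eigenvalues vary as the diagonal entries do. We let $c\to0$ and compute the common kernel of the limiting differentials.

Fix $k$. Write $Y_k=\sum a_{i,J}z_k^iz^J$ and $Y_0=\sum b_{i,J}z_k^iz^J$, where $z^J$ involves only the other variables. Let $\Omega$ be the group of $(d^p-1)$-th roots of unity. In logarithmic coordinates, the $k$-th component of the power map is perturbed by $Y_k/z_k^d-Y_0$. Hence a point $w\in\Omega^n$ of period $p$ gives the condition
$$\sum_{i<p}\psi(w^{d^i})=0,\qquad \psi=z_k\partial_k\big(Y_k/z_k^d-Y_0\big)=\sum_Jg_J(z_k)z^J,\tag{6}$$
where
$$g_J(z)=\sum_{i<d}(i-d)a_{i,J}z^{i-d}-\sum_{i<d}i\,b_{i,J}z^i.$$

A point $w$ of period $p$ with $w_k=0$ gives the condition
$$\sum_{i<p}\big(\partial_kY_k+\kappa Y_k\big)(w^{d^i})=0,\tag{7}$$
where $\kappa=2$ if $d=2$ and $\kappa=0$ otherwise. Indeed, let $\alpha$ be the fixed point of $f_k$ near $0$, with multiplier $\theta$. Then $\theta\,\dot\lambda_k/\lambda_k$ is the sum over the cycle of $\partial_k\dot f_k+f_k''(\alpha)\dot f_k/(1-\theta)$, and (7) is its limit.

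Fix $w_k$ of period $p$ in (6), and let the other coordinates range over $\Omega$. The characters $d^iJ$, for $J\ne0$ and $0\le i<p$, are nontrivial and distinct. So for $J\neq0$, the function $g_J$ vanishes at all points of period $p$ of $z^d$.

*Suppose $(d,p)\ne(2,2)$.* There are at least $2d$ such points, and $z^dg_J$ has degree at most $2d-1$. So $g_J=0$ for $J\ne0$.

Now give another coordinate period $p$. Then (6) says that $\sum_{i<p}g_0(w_k^{d^i})=0$ for all $w_k\in\Omega$. The exponents occurring are $\pm ad^i$ with $1\le a<d$ and $0\le i<p$. Two of them can agree modulo $d^p-1$ only if $ad^i+a'd^{i'}=d^p-1$. Comparing digit sums in base $d$ forces $p=2$ and $a=a'=d-1$.

So $g_0=0$ if $p\ge3$. If $p=2$, we get $Y_k=a_{1,0}z_k$ and $g_0=(1-d)a_{1,0}(z^{1-d}-z^{d-1})$, and (7) gives $a_{1,0}=0$. Thus $Y_k=0$ and $\partial_kY_0=0$ for every $k$, and the kernel is trivial.

*Suppose $d=p=2$.* Evaluation at the two primitive cube roots of unity gives $a_{1,J}=0$ and $b_{1,J}=-2a_{0,J}$ for $J\ne0$. Then (6) gives $b_{1,0}=-a_{1,0}$. If $|J|=2$, then $b_{1,J}=0$ for degree reasons. So $Y_k$ is linear and determines $\partial_kY_0$. Condition (7) becomes
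$$a_{1,0}+\sum_{j\ne k}a_{0,e_j}(w_j+w_j^2)=0$$
for all $(w_j)_{j\ne k}$ of period 2. If $n\ge3$, keep one coordinate of period 2 and let another take the values $0$ and $1$. This gives $Y_k=0$.

If $n=2$, both coefficients of each $Y_k$ are determined by the coefficient of $z_1z_2$ in $Y_0$. The kernel has dimension at most one, so $r_2\ge8>7=\nu_2$.

### 4.2. Period one

In the listed cases, $r_1\ge nN\ge\nu_1$. For $(n,d)=(3,4)$ this reads $93\ge85$. For $n=2$, $d\ge3$ it reads $d^2+3d-4\ge d^2+d+1$.

In all other cases $d=2$ or $n\ge3$, and there is a multi-index $M$ with
$$|M|=d,\qquad M_k+\min(2,d-2)\le d-1\quad\text{for all }k.\tag{8}$$
Take $X^0$ with general real roots. Consider the maps $X/(th)$, where $(X,h)$ is near $(X^0,z^M)$ and $\deg h\le d$. As $t\to0$, their fixed points give two families of limit functions.

- Near a zero $x$ of $X$, the eigenvalues multiplied by $t$ tend to $\alpha_k(x)/h(x)$. Here $\alpha_k(x)$ is the eigenvalue of $A_x$ near $m_k$.
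- Near the point $[e_k+e_l]$ at infinity, $k\neq l$, one eigenvalue is simple and close to $d$. It tends to an eigenvalue $\kappa_{kl}$ of the map induced by $X$ at infinity.

We show that these functions have rank $(n+1)N$ at $((I+\epsilon E)X^0,z^M)$ for small $\epsilon\ne0$. Here $E_{kl}=1$ for $k>l$, and $E_{kl}=0$ otherwise. Use the variations $(W+BX^0,\dot h)$, where $W_k\in U_k$, the matrix $B$ has zero diagonal, and $\dot h\in\mathrm{span}\{z^I:I\in\Sigma,\ I\ne M\}$. There are $(n+1)N$ parameters.

**Step 1: at $\epsilon=0$, the differential of $(\log(\alpha_k/h))_{k,x}$ is injective on the pairs $(W,\dot h)$.**

Let $u_k$ interpolate $-W_k/m_k$ on $Z$, with degree $<d$ in each variable. For an element of the kernel, all the $L_kW_k$ equal one function $\eta$, and
$$\eta h-\sum_ku_k\,\partial_kh-\dot h=0\quad\text{on }Z.\tag{9}$$

Fix $k$. Let $q_i$ be the monic orthogonal polynomials for counting measure on the roots of $P_k$. Write $u_k=\sum_{i<d}q_i(z_k)c_i$, with $c_i$ independent of $z_k$. Then $c_i$ is proportional to $\Theta_k(W_kq_i)$. Only terms of $W_k$ of $z_k$-degree at least $d-1-i$ contribute to this. Hence $c_0=0$ and $\deg c_i\le i+1$. Moreover $\eta=\sum_i(Tq_i)(z_k)\,c_i$.

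Suppose $\eta\ne0$, and let $\sum b_Iz^I$ be its homogeneous part of highest degree. By (1), the highest part of $u_k$ is
$$\sum_I \frac{b_I\,z^Iz_k}{d-1-i_k}.$$
Also, $b_I\ne0$ implies $i_k\le d-2$ and $|I|\le2i_k+2$ for every $k$. If $n\ge3$, the last inequality for the smallest $i_k$ shows that the largest is at most 2. So $i_k\le\min(2,d-2)$ in all our cases.

The highest part of the left side of (9) therefore contains $z^{I+M}$ with coefficient
$$b_I\Big(1-\sum_k\frac{M_k}{d-1-i_k}\Big),$$
which is nonzero because the sum exceeds 1. By (8), all exponents of this monomial are less than $d$. But the highest part of a polynomial vanishing on $Z$ lies in the ideal $(z_1^d,\dots,z_n^d)$. This is a contradiction.

So $\eta=0$. Then all $c_i$ vanish, so $W=0$, and (9) gives $\dot h=0$.

**Step 2: the directions $B$.**

By second order perturbation of simple eigenvalues, the derivative of $\log\alpha_k$ along $BX^0$ is $\epsilon\,\omega_k+O(\epsilon^2\|B\|)$, where
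$$\omega_k=\sum_{l\ne k}B_{\min(k,l),\max(k,l)}\frac{m_l}{m_k-m_l}.$$

Suppose there are nonzero kernel vectors for a sequence $\epsilon\to0$. By Step 1 we may normalize $\|B\|=1$, and then $(W,\dot h)=O(\epsilon)$. In the limit we obtain $B\ne0$ such that $(\omega_k)_k$ lies in the image of the map of Step 1, and $d\kappa_{kl}(BX^0)=0$ at $X^0$.

For $k<l$, the functional $\phi\mapsto\Theta_k\Theta_l(\phi_k-\phi_l)$ kills that image, since the terms from $h$ cancel and $\Theta L=0$. Its value on $\omega$ is
$$B_{kl}\,\Theta_k\Theta_l\frac{m_k+m_l}{m_k-m_l}=2B_{kl}\sum_{x_k,x_l}\frac1{m_k(m_k-m_l)}.$$
The sum is nonzero for general roots, because it tends to $d\sum_{x_k} m_k^{-2}>0$ when the roots of $P_l$ tend to $0$. So $B_{kl}=0$ for $k<l$.

Finally, differentiate the multiplier of $u\mapsto(u^d+B_{kl})/(1+B_{lk}u^d)$ at its fixed point near $1$. This gives $d\kappa_{kl}(BX^0)=-d\,(B_{kl}+B_{lk})$. Hence $B=0$, a contradiction. This proves Proposition 4. ∎

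## 5. Proof of Theorem C

As in [JX], we show that equal multipliers force an invariant algebraic correspondence, and that such a correspondence forces conjugacy. Ji and Xie obtain the correspondence from a dynamical André–Oort theorem in dimension one. We obtain it from an auxiliary polynomial, using the fact that cycles with equal Jacobians meet their critical sets at the same parameters.

### 5.1. Generic maps

A map over an algebraically closed field $\mathbb K\supset\mathbb C$ is *generic* if it lies over the generic point of $\mathcal H$.

By the monodromy theorem, the Galois group of the points of period $p$ over $\mathbb C(\mathcal H)$ is $\mathcal W=(\mathbb Z/p)\wr\mathfrak S_\nu$, where $\nu=\nu_p$. For $\nu\ge5$, let $\mathcal W^\circ$ be the subgroup generated by the conjugates of $\mathfrak A_\nu$. It is perfect and transitive on the points of period $p$. It lies in every subgroup of index less than $\nu$, since $\mathfrak A_\nu$ acts trivially on sets of size less than $\nu$.

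**Lemma 5.** *Let $f$ be generic.*

1. *A hypersurface of degree $\delta$ contains at most $(n+1)\delta d^{(n-1)p}$ points of period $p$.*
2. *The Jacobians of the $p$-cycles are nonzero and pairwise distinct.*
3. *No irreducible subvariety $V\subset\mathbb X$ with $0<\dim V<n$ is periodic.*
4. *No nonempty closed set $I\subset\mathbb P^n$ of codimension at least 2 satisfies $f^{-1}(I)=I$.*
5. *No field lies strictly between $f^*\mathbb K(\mathbb X)$ and $\mathbb K(\mathbb X)$.*

*Proof.* (1) Choose a valuation ring of $\mathbb K$ that specializes $f$ to the power map. The periodic points of the power map are simple, so reduction is injective on the fixed points of $f^p$. In each standard chart the reductions form a grid of side $d^p$. Apply the Schwartz–Zippel bound to the reduction of the hypersurface.

(2) The Galois group is doubly transitive on $p$-cycles. The power map has $p$-cycles with Jacobian $0$ and $p$-cycles with Jacobian $d^{np}$.

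(3) This is the argument of Fakhruddin [F2]. Periodic points of a polarized endomorphism are Zariski dense [F1, Theorem 5.1]. So a periodic $V$ contains points of arbitrarily large period $p$. It is defined over a finitely generated extension of $\mathbb C(\mathcal H)$, whose Galois group has image of bounded index in $\mathcal W$. For large $p$ this image contains $\mathcal W^\circ$. Thus $V$ contains all points of period $p$, contradicting (1).

(4) A component of $I$ of maximal dimension is periodic. Apply (3) to $f$ and, in the polynomial case, to the generic endomorphism induced at infinity. It follows that $I$ is finite. Its points are then periodic, and critical for $f|_{\mathbb X}$ or for the map at infinity. This contradicts the nonvanishing in (2), which also holds on $\mathbb P^1$ by the same transitivity argument.

(5) Write $f=(R_1/h,\dots,R_n/h)$, with $h=1$ in the polynomial case. On $\{x\ne y,\ h(x)h(y)\ne0\}$, the functions
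$$R(x)/h(x)-R(y)/h(y),\qquad\deg R\le d,$$
form a linear system without base points. For $h=1$, the associated map determines the direction of $x-y$ and the point $x+y$. So its image has dimension at least $2n-1>n$, and the same holds for generic $h$. By Bertini's theorem [J, Théorème 6.3], $n$ generic members cut out an irreducible variety. Hence the monodromy group of the cover $f$ is doubly transitive, and so primitive. ∎

For $\mathcal E$ and $\dim Y=n$, the next lemma follows from a theorem of Y. Zhang [ZY], which extends work of Pakovich and uses a similar ramification argument. We give a proof that also covers $\mathcal P$.

**Lemma 6.** *Let $f$ and $g$ each be generic. Let $Y\subsetneq\mathbb P^n\times\mathbb P^n$ be irreducible, surject onto both factors, and satisfy $(f\times g)(Y)=Y$. Then $f$ and $g$ are conjugate under $\mathbf G(\mathbb K)$.*

*Proof.* Periodic points of $f$ are dense. Over a suitable one, the fibre of $Y\cap\mathbb X^2$ is nonempty of pure dimension $\dim Y-n<n$. It has a $g$-periodic component, so Lemma 5(3) gives $\dim Y=n$.

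Let $E=\mathbb K(Y)$, let $E_1,E_2\subset E$ be the function fields of the two factors, and let $\phi=(f\times g)^*$. The decreasing fields $E_1\cdot\phi^jE$ stabilize at a finite extension $E'$ of $E_1$ with $E'=E_1\cdot\phi E'$.

Base change preserves unramifiedness. So if $E'/E_1$ ramifies over a prime divisor $V\subset\mathbb X$, it also ramifies over $f(V)$. There are only finitely many such divisors, so by Lemma 5(3) there are none. By purity of the branch locus and simple connectedness of $\mathbb X$, we get $E'=E_1$. By symmetry, $\phi^jE\subset E_1\cap E_2$ for large $j$.

Put $E''=\phi^jE_2$. Then $\phi^{2j}E_1\subset E''\subset E_1$ and $\phi E''\subset E''$. Let $i$ be maximal with $E''\subset\phi^iE_1$. Lemma 5(5) gives $\phi^iE_1=E''\cdot\phi^{i+1}E_1$. Iterating, $\phi^iE_1=E''\cdot\phi^{i+l}E_1$ for all $l$. Hence $\phi^iE_1=\phi^jE_2$.

The isomorphism $\phi^{-i}\phi^j:E_2\to E_1$ commutes with $\phi$. It defines a birational map $h$ with $h\circ f=g\circ h$. Write $h$ with coprime forms, and let $I$ be their common zero set. The two compositions are given by coprime forms with zero sets $f^{-1}(I)$ and $I$. So $f^{-1}(I)=I$, and $I=\emptyset$ by Lemma 5(4). Thus $h\in\mathrm{PGL}_{n+1}$. In the polynomial case, $h$ preserves the hyperplane at infinity by Lemma 5(3). ∎

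### 5.2. There are many critical cycles

In §5.2 and §5.3 we replace $\mathcal E$ by its cone of homogeneous lifts. Then $\mathcal H$ is open in an affine space of coefficients. Put $\mathcal N_p=\prod_cJ_c\in\mathbb C[\mathcal H]$, the product over all $p$-cycles.

**Lemma 7.** *Let $V$ be a hypersurface in coefficient space that contains the complement of $\mathcal H$. Let $R_p$ be a polynomial defining, with multiplicities, the part of the divisor of $\mathcal N_p$ not contained in $V$. For all large primes $p$,*
$$\deg R_p\ge(d^{p-1}-1)\,d^{(n-1)p}.$$

*Proof.* Let $\ell$ be the line of maps $f_s=(z_1^d+s,\ z_2^d+3,\dots,z_n^d+3)$. The preimage of $\ell$ in the normalization of $V$ has finitely many isolated points. So at all but finitely many points of $\ell$, every local branch of $V$ contains the germ of $\ell$.

There are $d^{p-1}-1$ values of $s$ for which $0$ has period $p$ under $z^d+s$. This is Gleason's lemma: the $p$-th iterate of $0$ is monic in $s$ with derivative $\equiv1\pmod d$, so its roots are simple. These sets are disjoint for different $p$, so for large $p$ they avoid the finite set above.

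At such an $f_s$, there are $d^{(n-1)p}$ cycles of period $p$ that meet $\{z_1=0\}$. They are simple, because all cycles of $z^d+3$ repel. Their Jacobians are holomorphic germs that vanish at $f_s$ but not identically on $\ell$. The product of these germs divides $\mathcal N_p$ and shares no branch with $V$. So it divides $R_p$.

By Hurwitz's theorem, a general line close to $\ell$ carries at least $d^{(n-1)p}$ zeros of $R_p$, counted with multiplicity, near each such $f_s$. ∎

### 5.3. Construction of the correspondence

**Proposition 8.** *Let $\Gamma\subset\mathcal H\times\mathcal H$ be irreducible and dominate both factors. If $\chi_p(f)=\chi_p(g)$ on $\Gamma$ for infinitely many primes $p$, then a general pair $(f,g)\in\Gamma$ is conjugate.*

*Proof.* Let $(f,g)$ be the generic point of $\Gamma$. Adjoin to $\mathbb C(\Gamma)$ an indeterminate $s$ and an indeterminate coefficient vector $f_1$, and put $f_0=f-sf_1$. Complete $s$ and the coordinates of $f_0,f_1$ to a transcendence basis. Let $k$ be the algebraic closure of the field generated by the basis elements other than $s$.

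Then $f$ and $g$ are defined over a finite extension $K$ of $k(s)$, and $f=f_0+sf_1$ runs over a generic line. By Bertini's theorem, the Galois group over $k(s)$ of the points of period $p$ of $f$ is still $\mathcal W$.

Below, $p$ is a large prime with $\chi_p(f)=\chi_p(g)$. All implied constants are independent of $p$.

**Step 1: a pair of points that is critical at many places.**

Let $F,G$ be homogeneous lifts of $f,g$. Put $j(x)=\det DF(x)$ and $j'(y)=\det DG(y)$. These are forms of degree $e=(n+1)(d-1)$. By genericity, their coefficients of $x_0^e$ and $y_0^e$ are nonzero.

Fix a finite nonempty set $S$ of places of $K/k$ such that, outside $S$, the lifts are integral, and these two coefficients and the two resultants are units. For elements of a finite Galois extension of $K$, sums over places $v$ are understood with an average over the extensions of $v$. Then $\sum_vv(a)=0$ for $a\ne0$.

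Lift each point $z$ of period $p$ to a vector $\tilde z$ with $F^p(\tilde z)=\tilde z$. It is unique up to a root of unity. Do the same for $g$. By the Nullstellensatz, $\|F(x)\|_v\ge c_v\|x\|_v^d$, with $c_v=1$ outside $S$. So all these lifts are integral outside $S$, and are bounded at $S$ independently of $p$.

The radial eigenvalue of $DF^p(\tilde z)$ is $d^p$. Therefore
$$v(J_c)=\sum_{z\in c}v(j(\tilde z)),$$
and similarly for $g$. Define
$$\gamma(z,w)=\sum_{v\notin S}\min\{v(j(\tilde z)),\,v(j'(\tilde w))\}.$$

By Lemma 5(2), each $p$-cycle $c$ of $f$ matches a unique $p$-cycle $c'$ of $g$ with $J_{c'}=J_c$. Nonnegative numbers with $\sum a_i=\sum b_l$ satisfy $\sum_{i,l}\min(a_i,b_l)\ge\sum a_i$. Hence
$$\sum_c\ \sum_{(z,w)\in c\times c'}\gamma(z,w)\ \ge\ \sum_{v\notin S}v(\mathcal N_p(f)).\tag{10}$$

The generic line misses every complex subvariety of codimension 2. So each of its points lies on at most one irreducible complex hypersurface. Let $V$ be the union of the complement of $\mathcal H$ and the irreducible complex hypersurfaces through the finitely many points lying under $S$. Then no zero of $R_p$ on the line lies under $S$. So the right side of (10) is at least $\deg R_p$.

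The left side of (10) has $p^2\nu_p=O(pd^{np})$ terms. By Lemma 7, there are a constant $c_0>0$ and a pair $\xi=(z,w)$ in matched cycles such that
$$\gamma(\xi)\ge c_0/p.\tag{11}$$

**Step 2: $\xi$ lies on a hypersurface of bidegree $(p^4,p^4)$ defined over $K$.**

Put $r=p^2$ and $m=p^4$. We use bases built from iterates, an idea of Baker [B] and Looper [L].

Every form of degree greater than $e$ lies in the complete intersection ideal $(F_0,\dots,F_n)$. So every form is a sum of terms $b(x)R(F(x))$, with $b$ a monomial of degree at most $e$ and $R$ a form. Repeating this for $R$, we find a basis $(u_\alpha)$ of the forms of degree $m$ consisting of products
$$b_0(x)\,b_1(F(x))\cdots b_l(F^l(x)),\qquad l\le\log_dm,$$
where the $b_i$ are monomials of degree at most $e$.

The coefficients of $u_\alpha$ are integral outside $S$. They have poles of order $O(m)$ at $S$, since those of $F^i$ have poles of order $O(d^i)$. The *values* $u_\alpha(\tilde z)$ have poles of order only $O(\log m)$, since all the $F^i(\tilde z)$ are bounded. Choose $(u'_\beta)$ in the same way for $G$.

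We seek a nonzero
$$Q=\sum q_{\alpha\beta}\,u_\alpha(x)\,u'_\beta(y),$$
where the $q_{\alpha\beta}\in K$ have poles only in $S$, of order at most a constant $C$. We require that the remainder of $Q$ vanish after division by $j^r$ in the variable $x_0$ and by $j'^r$ in the variable $y_0$.

This remainder has $O((rm^{n-1})^2)=O(m^{2n-1})$ coefficients. They are integral outside $S$, with poles of order $C+O(m)$ at $S$. To see the last bound, give $x_0$ a fixed weight so large that $x_0^e$ dominates $j$ in the weighted Gauss norm, and likewise for $y_0$. Division does not increase that norm.

So for $m\ge C$ we impose $O(m^{2n})$ linear conditions over $k$, with an implied constant independent of $C$. By Riemann–Roch, the space of candidates has dimension at least $(C-\mathrm{genus}(K))\binom{m+n}{n}^2$. A solution therefore exists for a large fixed $C$.

The form $Q$ lies in the ideal $(j^r,j'^r)$ over the ring of $S$-integers. If $Q(\tilde z,\tilde w)\ne0$, then (11) gives
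$$0=\sum_vv(Q(\tilde z,\tilde w))\ge r\gamma(\xi)-O(\log m)\ge c_0p-O(\log p).$$
This is false for large $p$. So $Q(\xi)=0$.

**Step 3: a large Galois orbit.**

Let $\mathcal G$ be the Galois group over $K$ of all points of period $p$ of $f$ and $g$. It respects the matching of cycles, so the kernel of $\mathcal G\to\mathfrak S_\nu$ is abelian. Its image in $\mathcal W$ has index at most $[K:k(s)]<\nu$, so it contains $\mathcal W^\circ$.

Let $\mathcal G^\circ$ be the last term of the derived series of $\mathcal G$. Its image still contains $\mathcal W^\circ$. It is a perfect extension of $\mathfrak A_\nu$ by an abelian group. So each nontrivial quotient has $\mathfrak A_\nu$ as a composition factor, and $\mathcal G^\circ$ has no proper subgroup of index less than $\nu$.

Put $O=\mathcal G^\circ\xi$. Each projection of $O$ meets every $p$-cycle of the corresponding map.

Call a field *admissible* if it is obtained from the fixed field of $\mathcal G^\circ$ by a finite tower of extensions of degree less than $\nu$. Its absolute Galois group still acts through all of $\mathcal G^\circ$. Suppose that a closed set is defined over an admissible field and has fewer than $\nu$ geometric components. Then each component through $\xi$ is defined over an admissible field, and hence contains $O$.

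Let
$$\Lambda=\{(a,b)\in\mathbb Z^2:(f^a\times g^b)(O)=O\},$$
where negative iterates are taken on periodic points. This lattice contains $p\mathbb Z^2$. Some element of $\mathcal G^\circ$ sends $z$ to $f(z)$, and it preserves the cycle of $w$. So $\Lambda$ contains a vector $(1,b)$ and has index at most $p$. By Minkowski's theorem, it contains a vector $(a,b)\ne0$ with $0\le a\le\sqrt p$ and $|b|\le\sqrt p$.

**Step 4: descent to an invariant subvariety.**

For any such $(a,b)$, put
$$\Psi_1=f^a\times g^{\max(b,0)},\qquad\Psi_2=\mathrm{id}\times g^{\max(-b,0)}.$$
These maps are finite and flat, and $\Psi_1(O)=\Psi_2(O)$. We measure degrees in the Segre embedding.

Start with a component $Y$ of $\{Q=0\}$ through $\xi$. By Step 3 it contains $O$. The set $Y'=\Psi_2^{-1}\Psi_1(Y)$ also contains $O$, and its degree is at most $e^{O(\sqrt p)}\deg Y$. If $Y\not\subset Y'$, replace $Y$ by a component of $Y\cap Y'$ through $\xi$, and repeat.

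There are at most $2n$ steps, since the dimension drops each time. By Bézout's inequality, all degrees and numbers of components remain $e^{O(\sqrt p)}$, which is less than $\nu$. So Step 3 applies at every stage. We end with an irreducible $Y$ such that
$$O\subset Y\subsetneq\mathbb P^n\times\mathbb P^n,\qquad\deg Y\le e^{O(\sqrt p)},\qquad\Psi_1(Y)=\Psi_2(Y).$$

Each projection of $Y$ has degree at most $\deg Y$, and contains at least $\nu\sim d^{np}/p$ points of period $p$. By Lemma 5(1), both projections equal $\mathbb P^n$.

Let $\delta\in[1,n]$ be the codimension of $Y$, and let $H_1,H_2$ be the hyperplane classes. The ratio
$$\varrho(Y)=\frac{Y\cdot H_1^nH_2^{n-\delta}}{Y\cdot H_1^{n-\delta}H_2^n}$$
is a quotient of positive numbers. By the projection formula, passing to the image under $f^i\times g^l$ multiplies it by $d^{\delta(i-l)}$. So $\Psi_1(Y)=\Psi_2(Y)$ forces $a=b$.

Since $0<a<p$ and $p$ is prime, it follows that $(1,1)\in\Lambda$. Run Step 4 again with $(a,b)=(1,1)$. The resulting $Y$ satisfies the hypotheses of Lemma 6. So $f$ and $g$ are conjugate over $\overline K$. Conjugacy is a constructible condition, so a general pair in $\Gamma$ is conjugate. ∎

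### 5.4. Conclusion

For part 1, choose $P$ by noetherianity so that equality of $\tau=(\chi_1,\dots,\chi_P)$ implies equality of every $\chi_p$. For part 2, put $\tau=(\mu_q,\chi_p)$. Let $\mathcal B_\tau$ be the closure of the constructible set of non-conjugate pairs with $\tau(f)=\tau(g)$. Its components are invariant under $\mathbf G\times\mathbf G$.

We claim that no component of $\mathcal B_\tau$ dominates both factors. In part 1 this is Proposition 8.

In part 2, let $\Gamma$ be one of the finitely many components of $\mathcal B_{\mu_q}$ that dominate both factors. Since $r_q=D$, we have $\dim\Gamma\le\dim\mathcal H+\dim\mathbf G$. By Proposition 8, for every large prime $p$ the equation $\chi_p(f)=\chi_p(g)$ defines a proper invariant closed subset of $\Gamma$. An invariant set that dominates a factor has dimension at least $\dim\mathcal H+\dim\mathbf G$, so this subset does not dominate. The claim follows.

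Remove from $\mathcal H$ the closures of the non-dominant projections of the components of $\mathcal B_\tau$. We obtain an invariant dense open set $U$ on which $\tau$ separates orbits. Then $\dim\tau(U)=D$, while $\dim\tau(\mathcal H\setminus U)<D$. After removing from $U$ the preimage of the closure of $\tau(\mathcal H\setminus U)$, every fibre of $\tau$ that meets $U$ is a single orbit. This proves Theorem C. ∎
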